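\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,stmaryrd,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Pf}{Pf}
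\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Mass-minimizing real flat chains]{On the structure of mass-minimizing
real flat chains of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every mass-minimizing real cycle of codimension two in a
Riemannian manifold is a countable positive combination of area-minimizing
integral cycles, plus a minimizing cycle whose density vanishes outside a set
of codimension four. This extends Siu's decomposition of closed positive
$(1,1)$-currents to all solutions of the real Plateau problem in codimension
two, and provides for them a counterpart of Almgren's regularity theorem. We
assume no rectifiability, no lower bound on the density, and no regularity of
the calibration.

We deduce a characterization of the connected boundaries, some multiple of
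which has the same least filling mass over the integers and over the reals.
\end{abstract}

\maketitle

\section{Introduction}

A real flat chain with finite mass need not look like a surface, or even like
an average of surfaces. Alberti and Marchese \cite{AM} showed that any such
chain is a piece of a cycle, and deduced that in codimension one it is an
integral of multiplicity-one rectifiable currents. In codimension two this is
false: Schioppa \cite{Sch} constructed normal currents with purely
unrectifiable support, answering a question of Morgan \cite[Problem 3.8]{Open}.

The real chains of greatest geometric interest are those which minimize mass.
By the work of Federer \cite{Fed74} they compute the stable norm in homology
and the asymptotic least area bounded by large multiples of a cycle, and they
are exactly the currents which admit a calibration. In general the calibration
is only bounded and measurable, see \cite{Liu}. In codimension one the coarea
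formula reduces real minimizers to integral ones, see \cite{Fed74,AB}. In
codimension two the two problems differ, as L.~C.~Young \cite{Young} discovered
for curves in $\R^4$. Gennaioli, Marinucci, Rindler and Turnbull \cite{GMRT}
recently proved that in Euclidean space the two minimal \emph{values} are
comparable, which settles the lifting question of \cite{AM} for the circle.
This leaves open what the real \emph{minimizers} look like. The theorems of
Allard \cite{All} and Almgren \cite{Alm,DS} do not apply to them, because their
density has no positive lower bound. A priori a sheet could lose its
multiplicity gradually to a diffuse cloud surrounding it.

In complex geometry this behaviour is excluded by a theorem of Siu \cite{Siu}.
A closed positive $(1,1)$-current is a countable positive combination of
complex hypersurfaces, plus a closed positive current whose density vanishes
outside countably many analytic sets of real codimension at least four. The
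purpose of this paper is to show that this decomposition is a consequence of
minimality alone.

\medskip

Throughout, $N$ is a smooth Riemannian manifold without boundary, of dimension
$d\ge4$, and
\[
k:=d-2 .
\]
The manifold need not be complete; for instance it may be the complement in
$\R^d$ of a prescribed boundary. We denote by $\mu_T$ the mass measure of a
$k$-current $T$ and by $\Theta_T$ its $k$-dimensional density. The dimension of
a set always means Hausdorff dimension. The remaining definitions are given in
Section~\ref{s:prelim}.

\begin{theorem}\label{t:main}
Let $T$ be a minimizing real $k$-cycle in $N$. There exist at most countably
many distinct numbers $\theta_j>0$, multiplicity-one rectifiable cycles $S_j$,
and a real cycle $R$, with mutually singular mass measures, such that
\begin{itemize}
\item[(i)] $T=\sum_j\theta_jS_j+R$ and $\mu_T=\sum_j\theta_j\mu_{S_j}+\mu_R$;
\item[(ii)] each $S_j$ is minimizing, and is a smooth embedded minimal
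submanifold outside a closed set of dimension at most $k-2$;
\item[(iii)] $R$ is minimizing, and $\Theta_R=0$ outside a set of dimension at
most $k-2$.
\end{itemize}
\end{theorem}

Theorem~\ref{t:main} is proved in Section~\ref{s:main}, together with the
following pointwise statement.

\begin{theorem}\label{t:regular}
Let $T$ be a minimizing real $k$-cycle in $N$. There is a set $\Sing(T)$ of
dimension at most $k-2$ with the following property. If $x\notin\Sing(T)$ and
$\Theta_T(x)>0$, then there are a neighbourhood $W$ of $x$ and a smooth
oriented minimal $k$-submanifold $M\ni x$, closed in $W$, such that
\[
T\res M=\Theta_T(x)\cur{M},
\]
and $T\res(W\setminus M)$ is a minimizing cycle in $W$ with density zero at $x$.
\end{theorem}

\begin{remark}
(i) The bound $k-2$ is optimal. The average of the complex lines through the
origin of $\C^2$, multiplied by $\R^{d-4}$, is a calibrated cycle. It is
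absolutely continuous, and it has density one on $\{0\}\times\R^{d-4}$.

(ii) One cannot expect any regularity of the support. A sum
$\sum_j2^{-j}\cur{L_j}$ of complex lines in $\C^2$ is minimizing, and both the
lines and their intersection points can be dense.

(iii) Minimality is essential. By \cite[Proposition 3.3]{AM}, any smooth
compactly supported $k$-vector field can be completed to a cycle by adding a
real rectifiable current. Hence the rectifiable part of a general cycle has a
boundary.

(iv) If $T$ has integer multiplicities, the remainder in
Theorem~\ref{t:regular} vanishes near $x$. We thus recover Almgren's bound on
the singular set for calibrated integral cycles of codimension two. Our proof
does not use Almgren's theory. It does not apply to area-minimizing cycles
which fail to minimize among real competitors.
\end{remark}

Positive currents for a general smooth calibration were studied by Harvey and
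Lawson \cite{HL,HL2}. Beyond the complex case, the published results closest to
ours require a smooth almost complex structure. See \cite{Elk} and
\cite[Appendix B]{TWZZ} for statements of Siu type, and \cite{RT} for the
regularity of pseudo-holomorphic integral $2$-cycles. For closed positive
currents Siu's theorem says more than Theorem~\ref{t:main}, since it also
gives the analyticity of the exceptional sets.

\medskip

Section~\ref{s:tilt} contains the estimate on which both theorems rest. It
says that the tangent planes of $T$, including those of its diffuse part, have
one derivative in $L^2$ up to a logarithm. Here $V$ is a measure on unit simple
$k$-vectors which represents $T$, see \S\ref{ss:varifold}.

\begin{theorem}\label{t:tilt}
Let $T$ be a minimizing real $k$-cycle in $N$. Every point of $N$ is the centre
of a coordinate ball $B_1$ such that, for some constant $C$ and every
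$0<r\le1/2$,
\[
\iint_{x\in B_1,\ |x-z|<r}|\xi-\zeta|^2\,dV(x,\xi)\,dV(z,\zeta)
\le C\,r^{k+2}\,|\log r| .
\]
\end{theorem}

To prove it we first show that the calibration, translated by a vector of
length $r$, still calibrates $T$ up to an error of order $r^2$. This is a form
of the classical method of difference quotients. In codimension two, planes
which are almost calibrated by the same form intersect almost positively, so
the integral above is controlled by a self-intersection number of $T$. We
estimate that number by an integration by parts, modelled on the
Chern--Levine--Nirenberg inequality \cite{CLN}; for the use of
self-intersections to control Lelong numbers see \cite{Dem}. The absence of a
K\"ahler form produces an error term, which turns out to involve only those
derivatives of the calibration that the translation estimate controls. The
logarithmic bound is then just strong enough to show that the density of $T$ is
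constant along $T$.

In Section~\ref{s:multiples} we return to the comparison of real and integral
fillings. For a connected boundary we show that either a finite multiple
attains the real minimum, or all real minimizers are diffuse.

\section{Minimizing real cycles}\label{s:prelim}

Our references for currents and varifolds are \cite{Fed,Sim}.

\subsection{Mass and minimality}
The \emph{comass} of a $k$-covector is its maximum on unit simple $k$-vectors,
and the \emph{mass norm} on $k$-vectors is the dual norm. A \emph{real
$k$-cycle} is a $k$-current $T$ in $N$ with locally finite mass and $\bd T=0$.
Locally, it is a real flat chain. We write $T=\tau\mu_T$, where $\mu_T$ is a
Radon measure and $\tau$ has mass norm one, and we denote the total mass by
$\M(T)$.

\begin{definition}
A real $k$-cycle $T$ is \emph{minimizing} if every point has a relatively
compact open neighbourhood $W$ such that $\mu_T(W)\le\mu_{T+\bd Q}(W)$ for
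every normal $(k+1)$-current $Q$ with compact support in $W$.
\end{definition}

Until the end of Section~\ref{s:main} we fix a minimizing cycle $T$ and write
$\mu:=\mu_T$.

\subsection{Local coordinates}
Around a given point we choose a chart whose image contains the closed ball
$\overline B_5\subset\R^d$ and whose domain lies in a set $W$ as above. Balls,
translations, convolutions and the norm $|\cdot|$ refer to these coordinates.
The Riemannian scalar product and norm of $k$-vectors at $x$ are denoted by
$g_x$ and $|\cdot|_x$; mass and comass are always Riemannian. We also fix an
isometric embedding $x\mapsto\bar x$ of a neighbourhood of $\overline B_5$ in
some $\R^n$. Constants denoted by $C$ may depend on these choices, on fixed
cutoff functions, and on $\mu(B_5)$.

Let $\phi$ be a smooth radial probability density on $\R^d$ which is positive
exactly on $B_1$, and set $\phi_r:=r^{-d}\phi(\cdot/r)$. Since $\phi$ is even,
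Taylor's formula gives a constant $C_0$ such that, for every $k$-vector $\xi$,
\begin{equation}\label{e:even}
\Big|\int|\xi|_{x+w}\,\phi_r(w)\,dw-|\xi|_x\Big|\le C_0r^2|\xi|_x
\qquad\text{if }B(x,r)\subset B_5 .
\end{equation}
Hence, if a $k$-form $\omega$ has comass at most one, so does
$(1+C_0r^2)^{-1}\omega*\phi_r$.

\subsection{Calibrations}
We use Federer's duality \cite{Fed74} in the following form.

\begin{lemma}\label{l:calibration}
There are smooth closed $k$-forms $\omega_i$ on $B_4$, of comass at most one,
such that
\[
\int_{B_4}\big(1-\langle\omega_i,\tau\rangle\big)\,d\mu\to0 .
\]
Consequently, if $f\ge0$ is a bounded Borel function and $fT$ is a cycle, then
$fT$ is minimizing.
\end{lemma}

\begin{proof}
In the space of $k$-currents with finite mass in $B_5$, consider the subspace
formed by the boundaries of compactly supported normal currents. The distance
of $T$ from this subspace is $\mu(B_5)$. By the Hahn--Banach theorem there is a
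linear functional $\ell$ of norm at most one which vanishes on the subspace and
satisfies $\ell(T)=\mu(B_5)$. On integrable $k$-vector fields, $\ell$ is
represented by a weakly closed measurable form $\omega$ of comass at most one.

Take $\eta\in C_c^\infty(B_5;[0,1])$ with $\eta=1$ on $B_4$. The masses of
$\eta T$ and $(1-\eta)T$ add up to $\ell(T)$, so
$\ell(\eta T)=\int\eta\,d\mu$. The current $\eta T$ is normal. By the homotopy
formula \cite[4.1.18]{Fed}, for small $r$ we have
$(\eta T)*\phi_r-\eta T=\bd Q_r+Q_r'$, where $Q_r$ is normal with compact
support in $B_5$ and $\M(Q_r')\to0$. Therefore
\[
\int\eta\,\langle\omega*\phi_r,\tau\rangle\,d\mu
=\ell\big((\eta T)*\phi_r\big)\to\int\eta\,d\mu ,
\]
and we can take $\omega_i:=(1+C_0r_i^2)^{-1}\omega*\phi_{r_i}$ with $r_i\to0$.

For the last assertion, let $Q$ be normal with compact support in $B_4$. Then
\[
\mu_{fT+\bd Q}(B_4)\ge\int_{B_4}f\,\langle\omega_i,\tau\rangle\,d\mu
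\to\mu_{fT}(B_4).\qedhere
\]
\end{proof}

\subsection{The varifold and the density}\label{ss:varifold}
Let $\Gr$ be the bundle of pairs $(x,\xi)$, where $\xi$ is a simple $k$-vector
with $|\xi|_x=1$, and let $P_\xi$ be the plane spanned by $\xi$. The unit ball
of the mass norm is the convex hull of the unit simple $k$-vectors. By
measurable selection there is thus a measure $V$ on $\Gr$ which projects to
$\mu$ and satisfies
\[
T(\omega)=\int\langle\omega(x),\xi\rangle\,dV(x,\xi).
\]
We say that $V$ \emph{represents} $T$. We write $\int_E\cdots dV$ for the
integral over the pairs with base point in $E$. The symbols $\nabla^\xi$ and
$\dv_\xi$ denote gradient and divergence along $P_\xi$.

Let $\Phi_t$ be the flow of a vector field with compact support in $B_5$. By
minimality,
\[
\mu(B_5)\le\mu_{(\Phi_t)_\sharp T}(B_5)
\le\int_{B_5}|(\Phi_t)_*\xi|_{\Phi_t(x)}\,dV ,
\]
with equality at $t=0$. Hence $V$, with orientations forgotten, is a stationary
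varifold. In terms of the embedding this means that
\begin{equation}\label{e:stationary}
\int\dv_\zeta X\,dV(z,\zeta)=-\int H(z,\zeta)\cdot X(z)\,dV(z,\zeta)
\qquad\text{for }X\in C^1_c(B_5;\R^n).
\end{equation}
Here $H(z,\zeta)$ is the trace on $P_\zeta$ of the second fundamental form of
the embedding. It is bounded, and normal to the embedded manifold at $\bar z$.

By the monotonicity formula \cite[5.1]{All}, the density $\Theta=\Theta_T$
exists at every point and is upper semicontinuous. It is computed with
Riemannian balls or, equivalently, with balls of $\R^n$, and is normalized to
be one on a submanifold. Moreover
\begin{equation}\label{e:growth}
\mu(B(x,r))\le Cr^k\qquad\text{for }x\in B_4,\ r\le1 .
\end{equation}
In particular $\mu\ll\Haus^k$.

Given $(z,\zeta)\in\Gr$, let $\pi^\perp$ be the orthogonal projection of $\R^n$
onto the orthogonal complement of the embedded plane $P_\zeta$, and set
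\[
h=h(x;z,\zeta):=|\pi^\perp(\bar x-\bar z)|+|x-z|^2 .
\]
The second term ensures that $\dist(x-z,P_\zeta)\le Ch$ in coordinates. The
next lemma is a version of the mean value inequality of Michael and
Simon~\cite{MS}.

\begin{lemma}\label{l:mean}
For every $x\in B_3$ and every nonnegative $u\in C_c^1(B_4)$,
\begin{gather}
\Theta(x)u(x)\le C\int\frac{|\nabla^\zeta u(z)|+u(z)}{|x-z|^{k-1}}
\,dV(z,\zeta),\label{e:mean}\\
\int_{B_3}\frac{h(x;z,\zeta)^2}{|x-z|^{k+2}}\,dV(z,\zeta)\le C .
\label{e:height}
\end{gather}
\end{lemma}

\begin{proof}
For $s>0$ put $\rho:=(|\bar z-\bar x|^2+s^2)^{1/2}$ and
$X:=u\,\rho^{-k}(\bar z-\bar x)$. Then
\[
\dv_\zeta X=ku\,\frac{s^2+|\pi^\perp(\bar z-\bar x)|^2}{\rho^{k+2}}
+\rho^{-k}\,\nabla^\zeta u\cdot(\bar z-\bar x).
\]
By \eqref{e:stationary}, the integral of the first term is at most the
right-hand side of \eqref{e:mean}. Where $|\bar z-\bar x|\le s$ we have
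$s^2\rho^{-k-2}\ge C^{-1}s^{-k}$, so \eqref{e:mean} follows as $s\to0$. For
\eqref{e:height}, fix $u$ equal to one on $B_3$ and use Fatou's lemma, noting
that $\int_{B_4}|x-z|^{1-k}\,d\mu(z)\le C$ by \eqref{e:growth}.
\end{proof}

\subsection{Classical results}\label{ss:classical}
We use the following three facts.
\begin{itemize}
\item[(a)] A stationary $k$-varifold whose density is at least one almost
everywhere is rectifiable \cite[5.5]{All}.
\item[(b)] There is $\eps_0=\eps_0(k,n)>0$ such that the support of a varifold
as in (a) is a $C^{1,\alpha}$ submanifold near each of its points of density
less than $1+\eps_0$ \cite[\S8]{All}.
\item[(c)] A locally flat cycle supported in a connected oriented $C^1$
submanifold $M$ of the same dimension is a constant multiple of $\cur M$. For
an integral flat cycle the constant is an integer \cite[4.1.31]{Fed}.
\end{itemize}
We also recall that a stationary $C^{1,\alpha}$ submanifold is smooth, by
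elliptic regularity.

\section{Proof of Theorem \ref{t:tilt}}\label{s:tilt}

Fix $0<r\le1/4$. By Lemma~\ref{l:calibration} we can choose a smooth closed
form $\omega$ on $B_4$, of comass at most one, such that
\begin{equation}\label{e:choice}
\int_{B_4}\big(1-\langle\omega,\xi\rangle\big)\,dV\le r^2 .
\end{equation}
No constant below depends on $r$ or on $\omega$. For $(x,\xi)\in\Gr$ with
$x\in B_{7/2}$, and for $|w|\le2r$, we define the \emph{defect}
\[
\delta_w(x,\xi):=|\xi|_{x+w}-\langle\omega(x+w),\xi\rangle\ \ge0 .
\]

Let $\Tan_\xi$ be the tangent space at $\xi$ to the cone of simple $k$-vectors.
It is spanned by the products $v\wedge\xi'$ with $v\in\R^d$ and
$\xi'\in\Lambda_{k-1}P_\xi$. We start from a quantitative form of the ``first
cousin principle'' of Harvey and Lawson.

\begin{lemma}\label{l:cousin}
For $x,\xi,w$ as above and every $\psi\in\Tan_\xi$,
\[
\big|\langle\omega(x+w),\psi\rangle-g_x(\xi,\psi)\big|
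\le C\big(\sqrt{\delta_w(x,\xi)}+r\big)\,|\psi| .
\]
\end{lemma}

\begin{proof}
Put $y:=x+w$ and write $\xi_0:=\xi/|\xi|_y=e_1\wedge\dots\wedge e_k$, where
$e_1,\dots,e_d$ is orthonormal at $y$. The number
$\delta:=1-\langle\omega(y),\xi_0\rangle$ satisfies $\delta\le C\delta_w$ and
$0\le\delta\le\sqrt{2\delta}$. An orthonormal basis of $\Tan_\xi$ consists of
$\xi_0$ and of the $k$-vectors $\psi$ obtained from it by replacing one factor
with some $e_j$, $j>k$. For such a $\psi$, the $k$-vector
$\xi_0\cos t+\psi\sin t$ is unit and simple for every $t$. Hence
$\langle\omega(y),\psi\rangle^2\le1-(1-\delta)^2\le2\delta$. It follows that
\[
|\langle\omega(y),\psi\rangle-g_y(\xi_0,\psi)|\le C\sqrt\delta\,|\psi|
\qquad\text{for all }\psi\in\Tan_\xi .
\]
Finally, $|g_y(\xi_0,\psi)-g_x(\xi,\psi)|\le Cr|\psi|$.
\end{proof}

\begin{lemma}\label{l:translation}
For every $|w|\le2r$ we have $\int_{B_3}\delta_w\,dV\le Cr^2$.
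\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B_{7/2};[0,1])$ with $\eta=1$ on $B_3$, and set
\[
D(w):=\int\eta^2\delta_w\,dV,\qquad D^*:=\sup_{|w|\le2r}D(w)<\infty .
\]
Denote by $\iota_w$ the contraction with $w$. Since $\omega$ is closed,
\[
\omega(\cdot+w)-\omega=d\beta,\qquad\text{where }\
\beta:=\int_0^1\iota_w\omega(\cdot+tw)\,dt .
\]
Since $\bd T=0$, we have $-T(\eta^2d\beta)=2T(\eta\,d\eta\wedge\beta)$.
Therefore
\[
D(w)=D(0)+\int\eta^2\big(|\xi|_{x+w}-1\big)\,dV
+2\int_0^1\!\!\int\eta\,\langle\omega(x+tw),\psi_w\rangle\,dV\,dt ,
\]
where $\psi_w:=w\wedge(\xi\res d\eta(x))$. Note that $\psi_w$ belongs to
$\Tan_\xi$, is linear in $w$, and satisfies $|\psi_w|\le Cr$.

Add this identity to the one for $-w$. We have $D(0)\le r^2$ by
\eqref{e:choice}, and $|\xi|_{x+w}+|\xi|_{x-w}-2\le Cr^2$. In the last
integrals we apply Lemma~\ref{l:cousin}; the terms $g_x(\xi,\psi_{\pm w})$
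cancel. As $D(-w)\ge0$, we obtain
\[
D(w)\le Cr^2+Cr\int_{-1}^1\!\int\eta\sqrt{\delta_{tw}}\,dV\,dt
\le Cr^2+Cr\sqrt{D^*}.
\]
Taking the supremum over $w$ gives $D^*\le Cr^2$.
\end{proof}

From now on the codimension matters. In the rest of this section we identify a
$k$-vector $\xi$ with the $2$-covector, still denoted by $\xi$, for which
\[
\alpha\wedge\xi=\langle\alpha,\xi\rangle\,dx^1\wedge\dots\wedge dx^d
\qquad\text{for every $k$-covector }\alpha .
\]
This identification has the following properties.
\begin{itemize}
\item A simple $k$-vector $\xi$ becomes a product $a\wedge b$ of two covectors
vanishing on $P_\xi$.
\item The norm $|\cdot|_x$ becomes the norm induced on $2$-covectors by the
scalar product $\gamma_x$ on covectors with matrix $\sqrt{\det g}\,g^{ij}$.
\item The cycle $T$ becomes a closed $2$-form $F$ with measure coefficients.
\item A $k$-form becomes a field $\sigma$ of skew bilinear forms on covectors.
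Its comass is at most one if and only if
$|\sigma(a,b)|\le|a|_{\gamma_x}|b|_{\gamma_x}$. It is closed if and only if
\begin{equation}\label{e:divfree}
\sum_j\bd_j\sigma^{ij}=0\qquad\text{for every }i,
\end{equation}
where $\sigma^{ij}:=\sigma(dx^i,dx^j)$ in any system of linear coordinates.
\end{itemize}
The \emph{Pfaffian} of a skew bilinear form $\sigma$ is the alternating
$4$-linear form
\[
\Pf_\sigma(a\wedge b\wedge c\wedge e):=
\sigma(a,b)\sigma(c,e)-\sigma(a,c)\sigma(b,e)+\sigma(a,e)\sigma(b,c).
\]
The next lemma is a stable version of the positivity of intersection of complex
hyperplanes.

\begin{lemma}\label{l:pfaffian}
Let $\sigma$ be a skew bilinear form on a Euclidean space $Y$, with
$|\sigma(a,b)|\le|a||b|$. If $\xi,\zeta\in\Lambda^2Y$ are unit and simple, then
\[
\Pf_\sigma(\xi\wedge\zeta)\ge\tfrac12|\xi-\zeta|^2
-2\big(1-\sigma(\xi)\big)-2\big(1-\sigma(\zeta)\big).
\]
\end{lemma}

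\begin{proof}
Write $\sigma(a,b)=Ja\cdot b$. Since $J$ is skew with norm at most one, the
operator $K:=\Lambda^2J$ is symmetric with norm at most one. Put
$s:=\sigma(\xi)$ and $t:=\sigma(\zeta)$. The formula
$K(a\wedge b)\cdot(c\wedge e)=\sigma(a,c)\sigma(b,e)-\sigma(a,e)\sigma(b,c)$
gives
\[
K\xi\cdot\xi=s^2,\qquad K\zeta\cdot\zeta=t^2,\qquad
K\xi\cdot\zeta=st-\Pf_\sigma(\xi\wedge\zeta).
\]
Hence
\[
(s+t)^2-2\Pf_\sigma(\xi\wedge\zeta)=K(\xi+\zeta)\cdot(\xi+\zeta)
\le|\xi+\zeta|^2=4-|\xi-\zeta|^2 .
\]
It remains to observe that $4-(s+t)^2\le4(2-s-t)$.
\end{proof}

We apply this to the smoothed calibration. On $B_3$ define
\[
\sigma:=(1+C_0r^2)^{-1}\,\omega*\phi_r,\qquad \Sigma:=\Pf_\sigma,\qquad
\Delta(x,\xi):=r^2+r^{-d}\int_{|w|\le2r}\delta_w(x,\xi)\,dw .
\]
Then $\sigma$ is closed and has comass at most one, and $\Sigma$ is a smooth
$4$-vector field with $|\Sigma|\le C$. Its divergence is the $3$-vector field
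$(\dv\Sigma)^{abc}:=\sum_j\bd_j\Sigma^{abcj}$. By Lemma~\ref{l:translation},
\begin{equation}\label{e:Delta}
\int_{B_3}\Delta\,dV\le Cr^2 .
\end{equation}

\begin{proposition}\label{p:Sigma}
Let $(x,\xi)\in\Gr$ with $x\in B_2$.
\begin{itemize}
\item[(i)] If $(z,\zeta)\in\Gr$ and $|x-z|\le r$, then
\[
\langle\Sigma(x),\xi\wedge\zeta\rangle\ge
C^{-1}|\xi-\zeta|^2-C\Delta(x,\xi)-C\Delta(z,\zeta).
\]
\item[(ii)] For every covector $a$,
\[
|\langle\dv\Sigma(x),\xi\wedge a\rangle|
\le Cr^{-1}\sqrt{\Delta(x,\xi)}\;|\xi\wedge a| .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) The number $\lambda:=|\zeta|_x$ satisfies $C^{-1}\le\lambda\le C$ and
$|\lambda-1|\le Cr$. Apply Lemma~\ref{l:pfaffian} to $\xi$ and $\zeta/\lambda$,
with the scalar product $\gamma_x$, and multiply by $\lambda$. This gives
\[
\langle\Sigma(x),\xi\wedge\zeta\rangle\ge
\tfrac\lambda2\,|\xi-\zeta/\lambda|_x^2
-2\lambda\big(|\xi|_x-\langle\sigma(x),\xi\rangle\big)
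-2\big(|\zeta|_x-\langle\sigma(x),\zeta\rangle\big).
\]
The first term is at least $C^{-1}|\xi-\zeta|^2-Cr^2$. By \eqref{e:even},
\[
|\zeta|_x-\langle\sigma(x),\zeta\rangle
\le Cr^2+\int\phi_r(w)\,\delta_{x+w-z}(z,\zeta)\,dw\le C\Delta(z,\zeta).
\]
The same bound with $(z,\zeta)=(x,\xi)$ takes care of the middle term.

(ii) Make a linear change of coordinates such that $dx^1,\dots,dx^d$ is
orthonormal for $\gamma_x$ and $\xi=dx^1\wedge dx^2$. This change and its
inverse are bounded by $C$. The space $\Tan_\xi$ is now spanned by the
$dx^p\wedge dx^i$ with $p\in\{1,2\}$. By Lemma~\ref{l:cousin}, the
corresponding entries $\omega^{pi}(x+w)$ differ from numbers independent of $w$
by at most $C(\sqrt{\delta_w}+r)$. Since $\nabla\phi_r$ has mean zero,
\begin{equation}\label{e:good}
|\nabla\sigma^{pi}(x)|\le Cr^{-1}\sqrt{\Delta(x,\xi)}
\qquad\text{for }p\in\{1,2\},\ 1\le i\le d .
\end{equation}
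We have no such bound for the other entries. However, only the components
$(\dv\Sigma)^{12i}$ with $i\ge3$ are paired with $\xi\wedge a$, and by
\eqref{e:divfree}
\begin{align*}
(\dv\Sigma)^{12i}
&=\sum_j\bd_j\big(\sigma^{12}\sigma^{ij}-\sigma^{1i}\sigma^{2j}
+\sigma^{1j}\sigma^{2i}\big)\\
&=\sum_j\big(\sigma^{ij}\,\bd_j\sigma^{12}-\sigma^{2j}\,\bd_j\sigma^{1i}
+\sigma^{1j}\,\bd_j\sigma^{2i}\big).
\end{align*}
Every derivative in the last line is covered by \eqref{e:good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tilt}]
Take $\eta\in C_c^\infty(B_2;[0,1])$ with $\eta=1$ on $B_1$. For $0<s\le1$ set
\[
E(s):=s^{-d}\iint_{|x-z|<s}\eta(x)^2|\xi-\zeta|^2\,dV\,dV,\qquad
G(s):=1+\int_s^1E(t)\,\frac{dt}t .
\]
These functions do not depend on $r$ or $\omega$. Since $d=k+2$, we must show
that $E(s)\le C|\log s|$ for $s\le1/2$. Consider the smooth closed $2$-forms
$F_s(x):=\int\phi_s(x-z)\,\zeta\,dV(z,\zeta)$ on $B_2$, and the
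self-intersection number
\[
I:=\int\eta(x)^2\,\langle\Sigma(x),\xi\wedge F_r(x)\rangle\,dV(x,\xi).
\]

\emph{Lower bound for $I$.} We have $\phi_r\ge C^{-1}r^{-d}$ on $B_{r/2}$, and
$\phi_r*\mu\le Cr^{-2}$ on $B_3$ by \eqref{e:growth}. Thus
Proposition~\ref{p:Sigma}(i) and \eqref{e:Delta} give
\begin{equation}\label{e:lower}
I\ge C^{-1}E(r/2)-Cr^{-2}\int_{B_3}\Delta\,dV\ge C^{-1}E(r/2)-C .
\end{equation}

\emph{Upper bound for $I$.} We have
$-s\,\bd_s\phi_s(w)=\sum_j\bd_j(w^j\phi_s(w))$. The forms $F*(w^j\phi_s)$ are
closed, and $\bd_j=d\,\iota_{e_j}$ on closed forms. Integrating in $s$ we find
\[
F_r-F_1=dA,\qquad
A(x):=\int_r^1\!\!\int\phi_s(x-z)\,\iota_{x-z}\zeta\;dV(z,\zeta)\,\frac{ds}s .
\]
Since $\zeta$ is simple, $\zeta\wedge\iota_{x-z}\zeta=0$. Moreover
$\iota_v\zeta=0$ for $v\in P_\zeta$. Therefore
\[
|\xi\wedge\iota_{x-z}\zeta|=|(\xi-\zeta)\wedge\iota_{x-z}\zeta|
\le C\,|\xi-\zeta|\;h(x;z,\zeta).
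\]
We apply the Cauchy--Schwarz inequality for the measure $\phi_s\,dV\,ds/s$.
Since $\int_0^1\phi_s(w)\,ds/s\le C|w|^{-k-2}$, the factor containing $h^2$ is
bounded, by \eqref{e:height}. We obtain
\[
|\xi\wedge A(x)|^2\le
C\int_r^1\!\!\int\phi_s(x-z)\,|\xi-\zeta|^2\,dV(z,\zeta)\,\frac{ds}s ,
\]
and consequently
\begin{equation}\label{e:A}
\int\eta^2\,|\xi\wedge A|^2\,dV\le C\,G(r).
\end{equation}
Now $|F_1|\le C$, and $F\wedge dA=d(F\wedge A)$ because $F$ is closed.
Integrating by parts,
\[
I\le C+\Big|\int\big\langle\dv(\eta^2\Sigma),\xi\wedge A\big\rangle\,dV\Big|
\le C+C\int\eta\,\frac{\sqrt\Delta}{r}\,|\xi\wedge A|\,dV .
\]
In the second inequality we used Proposition~\ref{p:Sigma}(ii), and we absorbed
the term containing $\nabla\eta$ by means of $\sqrt\Delta\ge r$. From
\eqref{e:Delta} and \eqref{e:A} we conclude that
\begin{equation}\label{e:upper}
I\le C\sqrt{G(r)} .
\end{equation}

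\emph{Conclusion.} As $G$ is nonincreasing and $G\ge1$, inequalities
\eqref{e:lower} and \eqref{e:upper} give $E(r/2)\le C\sqrt{G(r/2)}$. This holds
for every $r\le1/4$, and $E\le C$ on $[1/8,1]$. Hence $E\le C\sqrt G$ on
$(0,1]$. The function $\sqrt G$ is locally Lipschitz, and almost everywhere
\[
-s\,\frac{d}{ds}\sqrt{G(s)}=\frac{E(s)}{2\sqrt{G(s)}}\le C .
\]
Thus $\sqrt{G(s)}\le1+C|\log s|$, and the bound on $E$ follows.
\end{proof}

\section{Proof of Theorem \ref{t:main} and Theorem \ref{t:regular}}
\label{s:main}

We first show that every function of the density has zero Dirichlet energy
along $T$. It will be important that the approximation converges at
\emph{every} point.

\begin{proposition}\label{p:energy}
Let $\chi:\R\to[0,1]$ be of class $C^1$. There are $C^1$ functions
$u_\eps:B_1\to[0,1]$ such that, as $\eps\to0$,
\[
u_\eps(x)\to\chi(\Theta(x))\quad\text{for every }x\in B_1,
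\qquad\text{and}\qquad
\int_{B_1}|\nabla^\xi u_\eps|^2\,dV\to0 .
\]
\end{proposition}

\begin{proof}
Let $\kappa\ge0$ be a smooth radial function on $\R^n$ with integral one on the
$k$-planes through the origin, and set $\kappa_s:=s^{-k}\kappa(\cdot/s)$. We
take the support of $\kappa$ so small that, for $x,z\in\overline B_5$, the
condition $\bar x-\bar z\in\supp\kappa_s$ implies $|x-z|<s$. For $x\in B_1$ and
$s\le1/2$ define
\[
\Theta_s(x):=\int_{B_3}\kappa_s(\bar x-\bar z)\,d\mu(z).
\]
These functions are smooth and uniformly bounded, and $\Theta_s(x)\to\Theta(x)$
for every $x$ as $s\to0$.

Fix $(x,\xi)\in\Gr$ and a unit vector $v\in\R^n$ in the embedded plane $P_\xi$.
Using \eqref{e:stationary} with $X(z):=\kappa_s(\bar x-\bar z)\,v$, we get
\[
\bd_v\Theta_s(x)=\int\Big(\pi^\perp\nabla\kappa_s(\bar x-\bar z)\cdot\pi^\perp v
+\kappa_s(\bar x-\bar z)\,H\cdot v\Big)\,dV(z,\zeta).
\]
The integrand vanishes unless $|x-z|<s$. For such $z$ we have
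\[
|\pi^\perp\nabla\kappa_s(\bar x-\bar z)|\le Cs^{-k-2}h,\qquad
|\pi^\perp v|\le C\big(|\xi-\zeta|+s\big),\qquad |H\cdot v|\le Cs .
\]
The first bound holds because $\kappa$ is smooth and radial. The last holds
because $H$ is normal to the manifold at $\bar z$, while $v$ is tangent to it
at $\bar x$. By the Cauchy--Schwarz inequality and \eqref{e:growth},
\begin{equation}\label{e:gradient}
|\nabla^\xi\Theta_s(x)|\le C\,a_s(x)\,b_s(x,\xi),
\end{equation}
where
\[
a_s^2:=s^2+s^{-k-2}\int_{B(x,s)}h^2\,dV,\qquad
b_s^2:=1+s^{-k-2}\int_{B(x,s)}|\xi-\zeta|^2\,dV .
\]
By \eqref{e:height} and by Theorem~\ref{t:tilt} respectively,
\begin{equation}\label{e:ab}
\int_0^{1/2}a_s(x)^2\,\frac{ds}s\le C\quad\text{for every }x\in B_1,
\qquad\int_{B_1}b_s^2\,dV\le C|\log s| .
\end{equation}

We now average over the scales. Set
\[
L_\eps:=\int_\eps^{1/2}\frac{ds}{s|\log s|},\qquad
u_\eps:=\frac1{L_\eps}\int_\eps^{1/2}\chi(\Theta_s)\,\frac{ds}{s|\log s|} .
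\]
Since $L_\eps\to\infty$, the functions $u_\eps$ converge pointwise to
$\chi(\Theta)$. By \eqref{e:gradient}, the Cauchy--Schwarz inequality and the
first bound in \eqref{e:ab},
\[
|\nabla^\xi u_\eps(x)|^2\le\frac{C}{L_\eps^2}
\int_\eps^{1/2}\frac{b_s(x,\xi)^2}{|\log s|^2}\,\frac{ds}s ,
\]
where $C$ now depends also on $\chi$. The second bound in \eqref{e:ab} then
yields $\int_{B_1}|\nabla^\xi u_\eps|^2\,dV\le C/L_\eps$.
\end{proof}

The next corollary shows where the integer multiplicities come from.

\begin{corollary}\label{c:cycles}
For every bounded Borel function $f:\R\to[0,\infty)$, the current $f(\Theta)T$
is a minimizing cycle. If $c>0$ and $J\subset[c,\infty)$ is a Borel set, then
\[
S_J:=\Theta^{-1}\,T\res\{\Theta\in J\}
\]
is a minimizing rectifiable cycle with multiplicity one.
\end{corollary}

\begin{proof}
The statement is local. Let $\beta$ be a smooth $(k-1)$-form with compact
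support in $B_1$, and let $\chi$ and $u_\eps$ be as in
Proposition~\ref{p:energy}. Since $\bd T=0$,
\[
|T(u_\eps\,d\beta)|=|T(du_\eps\wedge\beta)|
\le C\|\beta\|_\infty\int_{B_1}|\nabla^\xi u_\eps|\,dV\to0 .
\]
By dominated convergence,
$\int\chi(\Theta)\langle d\beta,\tau\rangle\,d\mu=0$. As $\chi$ is arbitrary,
the push-forward under $\Theta$ of the signed measure
$\langle d\beta,\tau\rangle\mu$ is zero. Hence $f(\Theta)T$ is a cycle, and it
is minimizing by Lemma~\ref{l:calibration}.

Now take $f(t):=1/t$ on $J$ and $f:=0$ elsewhere, so that $f(\Theta)T=S_J$. The
measure $f(\Theta)V$ represents $S_J$, and is therefore a stationary varifold.
By the Lebesgue differentiation theorem for $\mu$, its density equals
$f(\Theta)\Theta=1$ at almost every point of $\{\Theta\in J\}$. By
\S\ref{ss:classical}(a), it is the varifold of a rectifiable set with
multiplicity one. Almost everywhere on this set, $\tau$ is thus an average of
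the two orientations of the tangent plane. Having mass norm one, it coincides
with one of them.
\end{proof}

\begin{definition}
For $x\in N$, let $\Theta^\sharp(x)$ be the infimum of
$\|\Theta\|_{L^\infty(W,\mu)}$ over all open neighbourhoods $W$ of $x$. By
upper semicontinuity, $\Theta^\sharp\le\Theta$. We set
\[
\Sing(T):=\{x\in N:\Theta^\sharp(x)<\Theta(x)\}.
\]
\end{definition}

\begin{proposition}\label{p:singular}
The set $\Sing(T)$ has dimension at most $k-2$.
\end{proposition}

\begin{proof}
The set $\Sing(T)\cap B_1$ is covered by countably many compact sets of the
form $K=\overline{B'}\cap\{\Theta\ge c\}$, where $\overline{B'}\subset B\subset
B_1$ are balls, $0<c'<c$, and $\Theta\le c'$ holds $\mu$-a.e.\ in $B$. Suppose
that one such $K$ has dimension greater than $k-2$. By Frostman's lemma there
are $t>k-2$ and a probability measure $\nu$ on $K$ with
$\nu(B(z,\rho))\le C\rho^t$ for all $z$ and $\rho$.

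We claim that the potential $U(z):=\int|x-z|^{1-k}\,d\nu(x)$ belongs to
$L^2(B,\mu)$. Indeed, for $\rho\le2$, Fubini's theorem and \eqref{e:growth}
give
\[
\int_B\nu(B(z,\rho))^2\,d\mu(z)\le C\rho^t\int\mu(B(x,\rho))\,d\nu(x)
\le C\rho^{t+k}.
\]
Since $U(z)\le C\sum_{j\ge-1}2^{j(k-1)}\nu(B(z,2^{-j}))$ on $B$, it follows
that
\[
\|U\|_{L^2(B,\mu)}\le C\sum_{j\ge-1}2^{-j(t-k+2)/2}<\infty .
\]

Let $u_\eps$ be given by Proposition~\ref{p:energy}, for a function $\chi$
equal to zero on $[0,c']$ and to one on $[c,\infty)$. Take
$\eta\in C_c^\infty(B;[0,1])$ with $\eta=1$ on $K$. We apply \eqref{e:mean} to
$u=\eta u_\eps$ and integrate in $x$ with respect to $\nu$. This gives
\[
c\int u_\eps\,d\nu\le C\,\|U\|_{L^2(B,\mu)}
\Big(\int_B\big(|\nabla^\zeta u_\eps|^2+u_\eps^2\big)\,dV\Big)^{1/2}.
\]
The left-hand side tends to $c$, because $u_\eps\to1$ at every point of $K$.
The right-hand side tends to zero, because the energy does and $u_\eps\to0$
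$\mu$-a.e.\ in $B$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:regular}]
Let $x\notin\Sing(T)$ with $\theta:=\Theta(x)>0$. Choose $c$ such that
$\theta/(1+\eps_0)<c<\theta$, and set $S:=S_{[c,\infty)}$. Since
$\Theta^\sharp(x)=\theta>c$, the point $x$ lies in the support of $S$. Since
$\mu_S\le\mu/c$, the density of $S$ at $x$ is less than $1+\eps_0$. By
Corollary~\ref{c:cycles} and \S\ref{ss:classical}(b), there is a neighbourhood
$W$ of $x$ such that $M:=W\cap\supp S$ is a $C^{1,\alpha}$ disc. By
\S\ref{ss:classical}(c), we have $S=\cur M$ in $W$ for a suitable orientation.
In particular $M$ is stationary, and hence smooth.

The current $T\res\{\Theta\ge c\}=\Theta S$ is also a cycle, by
Corollary~\ref{c:cycles}. Using \S\ref{ss:classical}(c) again, we find a
constant $\theta'\ge c$ such that $\Theta=\theta'$ at $\Haus^k$-a.e.\ point of
$M$. By upper semicontinuity, $\Theta\ge c$ on all of $M$. On the other hand,
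$\Theta<c$ at $\mu$-a.e.\ point of $W\setminus M$. Therefore, in $W$,
\[
T\res M=\theta'\cur M,\qquad T\res(W\setminus M)=T\res\{\Theta<c\}.
\]
It follows that $\Theta^\sharp(x)=\theta'$, that is, $\theta'=\theta$. The
second current is a minimizing cycle by Corollary~\ref{c:cycles}. Its mass
measure is $\mu-\theta\,\Haus^k\res M$, which has density zero at $x$. The
bound on the dimension of $\Sing(T)$ is Proposition~\ref{p:singular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(\theta_j)$ enumerate the positive numbers $\theta$ with
$\mu(\{\Theta=\theta\})>0$. There are at most countably many. Set
\[
S_j:=S_{\{\theta_j\}},\qquad R:=T\res\{\Theta=0\}.
\]
By Corollary~\ref{c:cycles} these are minimizing cycles, and each $S_j$ is
rectifiable with multiplicity one. By Theorem~\ref{t:regular},
\begin{equation}\label{e:values}
\text{every positive value taken by $\Theta$ outside $\Sing(T)$ is one of the
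$\theta_j$.}
\end{equation}
Moreover $\mu(\Sing(T))=0$, because $\mu\ll\Haus^k$. This proves (i).

The density of $S_j$ equals one $\mu_{S_j}$-a.e., so that
$\Sing(S_j)=\{\Theta_{S_j}>1\}$. By \S\ref{ss:classical}(b),(c), the cycle
$S_j$ is a smooth minimal submanifold near every other point of its support.
The points of the support near which this fails form a closed subset of
$\Sing(S_j)$. Thus (ii) follows from Proposition~\ref{p:singular}, applied to
$S_j$.

Finally, let $x\notin\Sing(T)$. If $\Theta(x)=0$, then clearly
$\Theta_R(x)=0$. Otherwise $\mu_R\le\mu\res(W\setminus M)$ near $x$, with $W$
and $M$ as in Theorem~\ref{t:regular}, and again $\Theta_R(x)=0$. This proves
(iii).
\end{proof}

\begin{remark}
If the minimizing cycle $T$ is rectifiable with real multiplicities, then
$R=0$, and Corollary~\ref{c:cycles} gives
\[
T=\int_0^\infty S_{(t,\infty)}\,dt,\qquad
\mu_T=\int_0^\infty\mu_{S_{(t,\infty)}}\,dt .
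\]
So $T$ is an integral of integral cycles without loss of mass, as in Morgan's
question \cite[Problem 3.8]{Open}.
\end{remark}

In the complex case $\Sing(T)$ is contained in countably many analytic sets of
real dimension at most $k-2$. Our argument bounds only the dimension, and
leaves the following open.

\begin{question}
Is $\Sing(T)$ countably $(k-2)$-rectifiable for every minimizing real cycle of
codimension two?
\end{question}

\section{Filling multiples of a boundary}\label{s:multiples}

Let $\Gamma\subset\R^d$ be a compact connected oriented $C^1$ submanifold of
dimension $d-3$, without boundary. The basic example is a closed curve in
$\R^4$. Denote by $A_m$ the least mass of an integral current with boundary
$m\cur\Gamma$, and by $A_\R$ the least mass of a normal current with boundary
$\cur\Gamma$. We call a normal current attaining $A_\R$ a \emph{real solution}.

Clearly $A_m\ge mA_\R$, and $A_m/m\to A_\R$ by \cite[5.8]{Fed74}. It may happen
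that $A_2<2A_1$ \cite{Young}, but always $A_1\le C(d)A_\R$
\cite[Theorem 1.1]{GMRT}. We show that the densities of the real solutions
determine whether the limit is attained, and at which multiple this first
happens.

\begin{theorem}\label{t:multiples}
For every $c>0$, the following are equivalent:
\begin{itemize}
\item[(i)] $A_m=mA_\R$ for some integer $m$ with $1\le m\le1/c$;
\item[(ii)] there is a real solution $T$ such that
$\{x\notin\Gamma:\Theta_T(x)\ge c\}$ has dimension greater than $d-4$.
\end{itemize}
In particular, if $A_m>mA_\R$ for every $m\ge1$, then every real solution has
density zero on $\R^d\setminus\Gamma$ outside a set of dimension at most $d-4$.
\end{theorem}

\begin{proof}
Assume (i), and let $S$ attain $A_m$. Then $S/m$ is a real solution, and its
density is at least $1/m\ge c$ on a set of positive $\Haus^k$ measure.

Assume (ii). Since $T$ is normal and $\Haus^k(\Gamma)=0$, we have
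$\mu_T(\Gamma)=0$. Apply Theorem~\ref{t:main} in $N=\R^d\setminus\Gamma$. The
set in (ii) is not contained in $\Sing(T)$. By \eqref{e:values}, the
decomposition thus contains a nonzero term $\theta S$ with $\theta\ge c$. The
current $S$ has finite mass and bounded support, so we may regard it as an
integer rectifiable current in $\R^d$. Its boundary is an integral flat cycle
supported in $\Gamma$. By \S\ref{ss:classical}(c), $\bd S=m\cur\Gamma$ for some
$m\in\Z$. Therefore
\[
A_\R=\M(T)=\theta\,\M(S)+\M(T-\theta S)
\ge\big(\theta|m|+|1-\theta m|\big)A_\R\ge A_\R .
\]
Equality holds throughout. Hence $0\le\theta m\le1$ and $\M(S)=mA_\R$. As
$S\ne0$, we conclude that $1\le m\le1/\theta\le1/c$ and $A_m=mA_\R$.
\end{proof}

For example, let $\Gamma$ be a closed curve in $\R^4$. If some real solution
has density greater than $1/2$ on a subset of $\R^4\setminus\Gamma$ of positive
dimension, then $A_1=A_\R$.

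The same argument applies in homology. If $N$ is compact, the \emph{stable
norm} $\|\alpha\|$ of a class $\alpha\in H_k(N;\R)$ is the least mass of a real
cycle in $\alpha$.

\begin{corollary}
Let $N$ be compact, and let $\alpha\in H_{d-2}(N;\R)$ be an extreme point of
the unit ball of the stable norm. If $\alpha$ is not a real multiple of an
integral class, then every real cycle of least mass in $\alpha$ has density
zero outside a set of dimension at most $d-4$.
\end{corollary}

\begin{proof}
Let $T$ be such a cycle. If the conclusion fails, the decomposition of
Theorem~\ref{t:main} contains a nonzero term $\theta S$, and
\[
1=\theta\,\M(S)+\M(T-\theta S)\ge\theta\,\|[S]\|+\|\alpha-\theta[S]\|\ge1 .
\]
Thus equality holds, and $\|[S]\|=\M(S)>0$. Since $\alpha$ is extreme, it
follows that $\alpha=[S]/\M(S)$. This is a contradiction, because $[S]$ is an
integral class.
\end{proof}

\end{document}
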